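\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\pl}{\partial}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Calder\'on problem with disjoint data]{The Calder\'on Problem with Disjoint Data on Riemann Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma_D,\Gamma_N$ be arbitrary non-empty open subsets of the boundary of a compact Riemann surface. We show that the Dirichlet-to-Neumann map of $\Delta_g+X+V$, with Dirichlet data supported in $\Gamma_D$ and Neumann data read on $\Gamma_N$, determines the surface and its conformal class, whatever the unknown lower order terms are. The potential behaves in the opposite way. On a planar domain, no conductivity is determined by two disjoint closed arcs. If the arcs lie on the same boundary circle, no potential is determined either, and its jets at interior points can be moved freely without changing the data. Finally, uniqueness with disjoint data fails in the Euclidean ball in every dimension $n\geq3$.
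\end{abstract}
\maketitle

\section{Introduction}

Calder\'on \cite{Ca} asked whether the coefficients of an elliptic equation can be read from the boundary values of its solutions. Let $(M,g)$ be a compact connected Riemannian manifold with smooth boundary, $\Delta_g$ its positive Laplacian, and
\[P=\Delta_g+X+V,\]
where $X$ is a vector field and $V$ a function. Throughout the paper, coefficients are smooth up to the boundary and $0$ is not a Dirichlet eigenvalue of $P$. Given non-empty open sets $\Gamma_D,\Gamma_N\subset\pl M$, the \emph{data of $P$ on $(\Gamma_D,\Gamma_N)$} are the map
\[\mc N:C_0^\infty(\Gamma_D)\to C^\infty(\Gamma_N),\qquad \mc Nf=\pl_nu|_{\Gamma_N},\qquad Pu=0,\quad u|_{\pl M}=f,\]
where $\pl_n$ is the interior unit normal.

When $\Gamma_D=\Gamma_N$ the problem is by now well understood. With full data, the potential of $\Delta+V$ in a Euclidean domain is determined, by Sylvester-Uhlmann \cite{SU} in dimension $n\geq 3$ and by Bukhgeim \cite{Bu} in the plane; planar conductivities had been treated by Nachman \cite{N} and Astala-P\"aiv\"arinta \cite{AP}. Guillarmou-Tzou \cite{GT1} recovered the potential on a known Riemann surface. An arbitrary arc $\Gamma_D=\Gamma_N$ suffices, by Imanuvilov-Uhlmann-Yamamoto \cite{IUY1} in the plane and by \cite{GT2} on surfaces. The surface itself was recovered by Lassas-Uhlmann \cite{LU} and Belishev \cite{Be} when $P=\Delta_g$, and by C\^arstea-Liimatainen-Tzou \cite{CLT} from full data in the presence of an unknown potential. For $n\geq3$, a recent preprint of OpenAI \cite{OAI} recovers a smooth metric from the data of $\Delta_g$ on one boundary patch.

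Much less is known when sources and receivers are kept apart, so that only transmission is measured. The question whether arbitrary sets $\Gamma_D,\Gamma_N$ determine the domain, the metric and the potential is raised in the introduction of \cite{GT1}, and the case of disjoint sets is among the open problems collected by Kenig-Salo \cite{KS}. On the positive side, Imanuvilov-Uhlmann-Yamamoto \cite{IUY2} proved that the potential on a simply connected planar domain is determined when $\Gamma_D$ and $\Gamma_N$ \emph{interlace}, that is, when there are four boundary points lying alternately in $\Gamma_D$ and $\Gamma_N$. On the negative side, Daud\'e-Kamran-Nicoleau \cite{DKN1,DKN2} used isospectral Sturm-Liouville operators to build counterexamples on warped cylinders, with $\Gamma_D$ and $\Gamma_N$ at opposite ends. They also found a conformal gauge for the metric in dimension $n\geq3$, which does not give two potentials on one manifold.

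We give a complete answer for the domain and the metric in dimension two.

\begin{theorem}\label{surface}
For $j=1,2$, let $(M_j,g_j)$ be a compact connected oriented Riemannian surface with boundary, and let $P_j=\Delta_{g_j}+X_j+V_j$ with $X_j,V_j$ complex valued. Let $\Gamma_D,\Gamma_N$ be arbitrary non-empty open subsets of $\pl M_1$, and identify $\Gamma_D\cup\Gamma_N$ with an open subset of $\pl M_2$ by a diffeomorphism. If $P_1$ and $P_2$ have the same data on $(\Gamma_D,\Gamma_N)$, then there is a conformal diffeomorphism $M_1\to M_2$ which is the identity on $\Gamma_D\cup\Gamma_N$.
\end{theorem}

The two sets may be small and far apart, and may lie on different boundary components. Nothing is assumed about the topology or the size of the lower order terms. One might expect the potential to be determined as well. In genus zero this fails, and it fails at every potential.

\begin{theorem}\label{planar}
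Let $(M,g)$ be a surface of genus zero, for instance a smooth bounded planar domain. Assume that $\Gamma_D$ and $\Gamma_N$ are contained in disjoint closed connected subsets of $\pl M$. Let $V$ be any real potential; if $\Gamma_D$ and $\Gamma_N$ lie on different components of $\pl M$, assume that the first Dirichlet eigenvalue of $\Delta_g+V$ is positive.

\textup{(i)} There is a smooth family $(V_t)_{|t|<\epsilon}$ of pairwise distinct real potentials, with $V_0=V$, such that all the operators $\Delta_g+V_t$ have the same data on $(\Gamma_D,\Gamma_N)$.

\textup{(ii)} Suppose that $\Gamma_D$ and $\Gamma_N$ lie on the same component. Then for every finite set $Z$ of interior points and every $k$, the $k$-jets on $Z$ of the real potentials having the same data as $V$ fill a neighbourhood of the $k$-jet of $V$.
\end{theorem}

For a conductivity $\gamma>0$, the data are the currents $\gamma\pl_nu|_{\Gamma_N}$, where ${\rm div}(\gamma\nabla u)=0$ and $u|_{\pl M}\in C_0^\infty(\Gamma_D)$.

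\begin{coro}\label{conductivity}
Let $M,\Gamma_D,\Gamma_N$ be as in Theorem \ref{planar}. Every smooth conductivity belongs to a family of pairwise distinct smooth conductivities with the same boundary values and the same data on $(\Gamma_D,\Gamma_N)$.
\end{coro}

Two open subsets of a circle with disjoint closures either interlace or lie in disjoint closed arcs. With \cite{IUY2}, Theorem \ref{planar} therefore settles the problem for such sets on a simply connected domain: \emph{if they interlace, every real potential is determined, and otherwise none is}.

In dimension $n\geq 3$, Kenig-Sj\"ostrand-Uhlmann \cite{KSU} recover the potential when $\Gamma_D$ and $\Gamma_N$ are neighbourhoods of the back and front faces of the domain, as seen from an exterior point. For a ball, these faces are two complementary caps. Our last result shows that uniqueness is lost as soon as the caps are separated by a band, however thin.

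\begin{theorem}\label{ball}
Let $n\geq3$, and let $\Gamma_D,\Gamma_N$ be contained in disjoint closed round caps of the boundary of the unit ball of $\rr^n$. There are non-zero potentials $V_1,V_2\geq0$, smooth on the closed ball and with disjoint supports, such that $\Delta+V_1$ and $\Delta+V_2$ have the same data on $(\Gamma_D,\Gamma_N)$. There are also two distinct smooth conductivities, equal to $1$ on the boundary, with the same data.
\end{theorem}

We do not know whether two separated arcs determine the potential on a surface of positive genus. The proof of Theorem \ref{planar} breaks down there because certain closed forms acquire periods.

The usual route to Theorem \ref{surface} is not available, since the kernel of $\mc N$ is smooth when the two sets are disjoint and so has no symbol. We use its Taylor series at a point $(p,q)\in\Gamma_N\times\Gamma_D$ instead. Linear algebra on this series produces a solution with a pole of order at most $k+1$ at $q$ and a zero of order at least $k+1$ at $p$. A Carleman estimate shows that the ratio of its leading coefficients at the two points grows like $e^{kR(p,q)}$, where $R$ does not depend on $X$ or $V$, and $R$ determines the surface. The idea that high order interpolation detects a Green function comes from rational approximation \cite{Wa}, and recovering a surface through its functions is in the spirit of \cite{LU,Be}. This occupies Sections \ref{weights} to \ref{recovery}.

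Theorem \ref{planar} rests on the classical transformation of Moutard \cite{Mo}, applied twice as in Taimanov-Tsarev \cite{TT}. The effect of such transformations on boundary operators was studied by Novikov-Taimanov \cite{NT}. The new point is that the generating solutions and the constants of integration can be chosen so that disjoint data do not change at all. Theorem \ref{ball} uses separation of variables, as do \cite{DKN1,DKN2}, in coordinates for which the smooth connected boundary of the ball splits into two ends and a lateral side.

\section{Harmonic Weights on the Double of a Riemann Surface}\label{weights}

\subsection{The double}
Let $M$ be a compact connected oriented surface with boundary and with a conformal structure. Its double $S$ is a closed Riemann surface containing $M$, with an antiholomorphic involution $\iota$ whose fixed set is $\pl M$. Near a point of $\pl M$, we call a holomorphic coordinate $z=x+iy$ \emph{adapted} if it is centred at that point, $z\circ\iota=\bar z$, and $M=\{y\geq0\}$.

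Fix a smooth $\iota$-invariant conformal metric $g_0$ on $S$. Let $\mc G$ be the symmetric Green function of mean zero, normalized by
\[\Delta_{g_0}\mc G(\cdot,z')=-2\pi\delta_{z'}+\frac{2\pi}{{\rm Area}(S)}.\]
Then $\mc G(\iota z,\iota z')=\mc G(z,z')$, and $\mc G(z,z')-\log|z-z'|$ is smooth near the diagonal in any holomorphic chart.

Let $p\neq q$ be points of $\pl M$, and let $s,s'$ be smooth coordinates on $\pl M$ near them. Our weight is
\[\varphi:=\mc G(\cdot,p)-\mc G(\cdot,q).\]
It is $\iota$-invariant and harmonic on $S\setminus\{p,q\}$. There are adapted coordinates $z$ at $p$ and $w$ at $q$, with $|dz/ds|(p)=|dw/ds'|(q)=1$, and real constants $\alpha,\beta$ such that
\begin{equation}\label{normal}
\varphi=\log|z|+\alpha\ \text{ near }p,\qquad \varphi=-\log|w|+\beta\ \text{ near }q.
\end{equation}
Indeed, let $z_0$ be any adapted coordinate with $|dz_0/ds|(p)=1$. Then $\varphi-\log|z_0|=\alpha+\operatorname{Re}h$ with $h$ holomorphic, real on $\pl M$ and vanishing at $p$, and we take $z=z_0e^h$. The construction at $q$ is the same. We define
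\[R(p,q):=\alpha-\beta.\]
Let $p$ and $q$ vary in disjoint arcs, keeping the coordinates $s,s'$ fixed. By the definition of $\varphi$, the function $R(p,q)+2\mc G(p,q)$ is the sum of a function of $p$ and a function of $q$. Hence
\begin{equation}\label{mixed}
\pl_s\pl_{s'}R=-2\,\pl_s\pl_{s'}\mc G.
\end{equation}

\subsection{The function $R$ determines the surface}

\begin{proposition}\label{algebra}
Let $I,J$ be disjoint open arcs, identified with arcs in the boundaries of two surfaces $M_1,M_2$. If $R_1=R_2$ on $I\times J$, there is a conformal diffeomorphism $M_1\to M_2$ which is the identity on $I\cup J$.
\end{proposition}

\begin{proof}
On $S\times S$ consider
\[B(z,z'):=2\,\pl_z\pl_{z'}\big(\mc G(z,z')+\mc G(z,\iota z')\big)\,dz\otimes dz'.\]
Away from the poles, $\pl_z\pl_{\bar z}\mc G(z,z')$ does not depend on $z'$. Also $\pl_z\pl_{z'}\log|z-\bar z'|=0$. It follows that $B$ is a symmetric meromorphic bidifferential, whose only singularity is the double pole $(z-z')^{-2}dz\otimes dz'$ along the diagonal. The function in parentheses is $\iota$-invariant in each variable, so the pull-back of $B$ to $I\times J$ is $\pl_s\pl_{s'}\mc G\,ds\otimes ds'$. By \eqref{mixed}, $B_1=B_2$ on $I\times J$.

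Fix $q_0\in J$. For $q\in J$ set $F_q:=B(\cdot,q)/B(\cdot,q_0)$, using $ds'$ to trivialize the second factor. These are meromorphic functions on $S$, non-constant for $q\neq q_0$. They separate all points outside the finite set of zeros and poles of $B(\cdot,q_0)$. Indeed, suppose that $F_q(z_1)=F_q(z_2)$ for all $q\in J$. Then $B(z_1,\cdot)$ is a non-zero multiple of $B(z_2,\cdot)$ on $J$, hence on $S$, and comparing poles gives $z_1=z_2$. Therefore the $F_q$ generate the field of meromorphic functions of $S$, since a proper subfield would correspond to a branched covering of degree at least two.

The functions $F^1_q$ and $F^2_q$ attached to the two surfaces agree on $I$. A polynomial in finitely many of them vanishes on $S_j$ if and only if it vanishes on $I$. Thus $F_q^2\mapsto F_q^1$ defines an isomorphism of function fields over $\cc$. It is induced by a biholomorphism $\Phi:S_1\to S_2$ with $F^2_q\circ\Phi=F^1_q$. By the separation property, $\Phi$ fixes all but finitely many points of $I$, hence all of them.

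Exchanging the roles of $I$ and $J$ gives a biholomorphism $\Psi:S_1\to S_2$ which is the identity on $J$. Then $(\Phi\times\Psi)^*B_2=B_1$ on $I\times J$, hence on $S_1\times S_1$. Comparing the polar sets shows that $\Phi=\Psi$. Finally $\Phi\circ\iota_1=\iota_2\circ\Phi$, because these antiholomorphic maps agree on $I$. So $\Phi$ maps $M_1$ onto $M_2$ or onto $\iota_2M_2$, and $\Phi$ or $\iota_2\circ\Phi$ is the required map.
\end{proof}

\section{Carleman Estimate for Harmonic Weights with Poles}

In this section and the next two, we multiply $P$ by a positive function so that its principal part is $\Delta_{g_0}$. This does not change its solutions. We extend $X$ and $V$ to $S$ so as to be $\iota$-invariant. They are then bounded, and the odd extension of a solution which vanishes on an arc of $\pl M$ is an $H^2_{\rm loc}$ solution across that arc. Norms are those of $L^2(S,g_0)$, and $\delta$ is the distance to $\{p,q\}$.

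\begin{proposition}\label{carleman}
There are an integer $A>0$ and a constant $C$ with the following property. Let $\tau\in\rr$, $o\in\{p,q\}$ and $W=\tau\varphi-A\,\mc G(\cdot,o)$. If $v\in H^2_{\rm loc}(S\setminus\{p,q\})$ satisfies $e^Wv=O(\delta^2)$ and $e^W|dv|=O(\delta)$ near $p$ and $q$, then
\[\|e^Wv\|\leq C\|e^WPv\|.\]
\end{proposition}

\begin{proof}
On $S\setminus\{p,q\}$ we have $-\Delta_{g_0}W=2\pi A/{\rm Area}(S)$, independently of $\tau$. Let $h$ be a function or a $(1,0)$-form with compact support in $S\setminus\{p,q\}$. Integration by parts gives the Bochner-Kodaira inequality
\[\|e^W\bar\pl h\|^2\geq (cA-C_0)\|e^Wh\|^2,\]
where $c>0$ and $C_0$ depend only on $g_0$. In a flat chart this is the identity $[D^*,D]=2W_{z\bar z}$ for $D=\pl_{\bar z}-W_{\bar z}$; the constant $C_0$ bounds the curvature term which appears for forms. The complex conjugate inequality holds for $\pl$. Since $\Delta_{g_0}v$ is a constant multiple of $\star\bar\pl\pl v$, and also of $\star\pl\bar\pl v$, we obtain for large $A$
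\[A\|e^Wv\|+A^{1/2}\|e^Wdv\|\leq C_1\|e^W\Delta_{g_0}v\|\]
when $v$ has compact support, with $C_1$ independent of $A$ and $\tau$. We fix $A$ large enough to absorb $Xv+Vv$.

For general $v$, apply the estimate to $\chi_\epsilon v$, where $\chi_\epsilon$ vanishes for $\delta<\epsilon$ and equals $1$ for $\delta>2\epsilon$. The term $e^W[P,\chi_\epsilon]v$ is bounded uniformly in $\epsilon$ and is supported in a set of area $O(\epsilon^2)$. It therefore tends to $0$ in $L^2$.
\end{proof}

\section{Solutions with a Pole on the Boundary}\label{poles}

Fix distinct points $p\in\Gamma_N$ and $q\in\Gamma_D$, boundary coordinates $s,s'$ centred at them, and the coordinates $z,w$ of \eqref{normal} on disjoint discs of radius $r_0<1$. Fix an integer $m\geq A+5$ and put $N=m+3$. The integer $k$ will tend to infinity, and constants denoted by $C$ do not depend on it. For two vectors depending on $k$, we write $\mathbf a\approx\mathbf b$ if
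\[|\mathbf a|\leq Ck^C|\mathbf b|\qquad\text{and}\qquad|\mathbf b|\leq Ck^C|\mathbf a|.\]
This holds if $\mathbf a=T\mathbf b$ for a triangular $m\times m$ matrix $T$ whose entries are $O(k^C)$ and whose diagonal entries are bounded away from $0$. We call such a matrix \emph{admissible}.

\subsection{Local solutions}
The two lemmas of this subsection are stated at $p$ and hold equally at $q$. Let $\chi$ be a cutoff function supported in $\{|z|<r_0\}$ and equal to $1$ near $0$.

\begin{lemma}\label{local}
For each integer $\ell$ with $|\ell|>N+2$ there is a function on $M\setminus\{p\}$ of the form
\[e_\ell=\frac{\chi}{2i}\big(z^\ell Q_\ell^+-\bar z^{\,\ell}Q_\ell^-\big)\qquad\text{with}\qquad |Pe_\ell|\leq C\ell^2|z|^{\ell+N}.\]
Here $Q^\pm_\ell$ are polynomials in $(z,\bar z)$ of degree at most $N+1$, equal to $1$ on the real axis, with coefficients bounded independently of $\ell$.
\end{lemma}

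\begin{proof}
Up to a smooth positive factor, $P=-4\pl_z\pl_{\bar z}+L$ with $L$ of order one. Write $Q^+_\ell=\sum b_{ij}z^i\bar z^j$ with $b_{00}=1$, and note that
\[\pl_z\pl_{\bar z}(z^{\ell+i}\bar z^j)=(\ell+i)j\,z^{\ell+i-1}\bar z^{j-1}.\]
Suppose that the $b_{ij}$ with $i+j<d$ have been chosen, where $1\leq d\leq N+1$. The terms of degree $\ell+d-2$ in the Taylor expansion of $L(z^\ell Q^+_\ell)$ involve only these coefficients. They are multiples of $z^{\ell+i-1}\bar z^{j-1}$ with $i+j=d$, $i\geq0$, $j\geq1$, and their coefficients are $O(|\ell|)$. We cancel them by a bounded choice of the $b_{ij}$ with $i+j=d$, $j\geq1$. We then choose $b_{d0}$ so that $\sum_{i+j=d}b_{ij}=0$. At the end $P(z^\ell Q_\ell^+)=O(|\ell||z|^{\ell+N})$.

The polynomial $Q^-_\ell$ is constructed with $z$ and $\bar z$ exchanged. The derivatives of $\chi$ are supported where $|z|$ is bounded below, so they contribute $O(\ell^2|z|^{\ell+N})$.
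\end{proof}

The function $e_\ell$ vanishes on $\pl M\setminus\{p\}$, and $e_\ell=\im z^\ell+O(|z|^{\ell+1})$. Near $0$ on the real axis,
\begin{equation}\label{trace}
\pl_ye_\ell=\ell x^{\ell-1}+x^\ell\times(\text{a polynomial with bounded coefficients}).
\end{equation}
We denote by $f_\ell$ the corresponding functions for the transpose $P^t$ of $P$ with respect to ${\rm dv}_{g_0}$. A superscript $p$ or $q$ will indicate the point.

\begin{lemma}\label{peel}
Let $a\in\zz+\frac12$. Let $v$ be smooth on $\{0<|z|<r_0,\ y\geq0\}$ and vanish for $y=0$. Suppose that $v=O(|z|^a)$ and $Pv=O(|z|^{a-1})$. Then for some $d\in\cc$,
\[v=d\,\im z^{a+1/2}+O(|z|^{a+1}),\]
and the gradient of the remainder is $O(|z|^a)$.
\end{lemma}

\begin{proof}
Extend $v$ to be odd. Interior estimates on dyadic annuli give $dv=O(|z|^{a-1})$, and so $\pl_z\pl_{\bar z}v=O(|z|^{a-1})$. Since $a+1$ is not an integer, there is an odd function $v'=O(|z|^{a+1})$ with $\pl_z\pl_{\bar z}v'=\pl_z\pl_{\bar z}v$ near $0$. It is obtained by integrating against $\log|z-\zeta|$, after removing finitely many terms of the expansion of this kernel at $z=0$ or at $\zeta=0$. The difference $v-v'$ is odd, harmonic and $O(|z|^a)$, so its Laurent series starts with a multiple of $\im z^{a+1/2}$. The gradient bound again follows from interior estimates.
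\end{proof}

\subsection{Construction of the solution}
Let $K(\cdot,s')$ be the Poisson kernel of $P$ with respect to the measure $ds'$. The data determine the Schwartz kernel of $\mc N$ near $(p,q)$, which is
\[\mc N(s,s')=\rho(s)\,\pl_nK(s,s')\sim\sum_{i,j\geq0}\mc N_{ij}\,s^is'^j.\]
Here $\pl_n$ now refers to $g_0$, and the smooth function $\rho>0$ accounts for the change of metric. By Green's formula there is also a smooth function $\rho'>0$ such that
\begin{equation}\label{green}
\int_MK(\cdot,s')\,P^th\ {\rm dv}_{g_0}=\rho'(s')\,\pl_nh(s')\qquad\text{if }h\in C^\infty(M),\ h|_{\pl M}=0.
\end{equation}

For each $k$ choose $(c_0,\dots,c_k)\neq0$ such that
\begin{equation}\label{pade}
a_i:=\sum_{j=0}^k\mc N_{ij}c_j\qquad\text{vanishes for }0\leq i<k.
\end{equation}
This is possible because there are $k$ equations and $k+1$ unknowns. Write $[h]_j$ for the $j$-th Taylor coefficient of a function $h(s')$ at $0$, and set
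\[u(\cdot):=\sum_{j=0}^kc_j\,[K(\cdot,s')]_j.\]
This is the solution of $Pu=0$ whose Dirichlet datum is a non-zero distribution supported at $q$, so $u\neq0$. It is smooth on $M\setminus\{q\}$ and vanishes on $\pl M\setminus\{q\}$. The standard bounds for the derivatives of the Poisson kernel give $u=O(|w|^{-k-1})$ at $q$. The Taylor series of $\rho\,\pl_nu$ at $p$ is $\sum a_is^i$.

Apply Lemma \ref{peel} at $p$ with $a=\frac12,\frac32,\dots,k-\frac12$ in turn. Each coefficient $d$ vanishes by \eqref{pade}, so $u=O(|z|^{k+1/2})$. Now apply the lemma $m$ more times at $p$ and $m$ times at $q$, subtracting at each step a multiple of the appropriate $e_\ell$. We obtain
\begin{equation}\label{expansion}
\begin{aligned}
u&=\sum_{\ell=k+1}^{k+m}d^p_\ell\,e^p_\ell+O(|z|^{k+m+1/2})&&\text{at }p,\\
u&=\sum_{\ell=k-m+2}^{k+1}d^q_\ell\,e^q_{-\ell}+O(|w|^{m-k-3/2})&&\text{at }q.
\end{aligned}
\end{equation}
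The gradients of the remainders satisfy the corresponding bounds. The constants in these remainders may depend on $k$ in any way; they will only be used qualitatively.

We define six vectors of $\cc^m$. The first four are
\[\mathbf a=(a_k,\dots,a_{k+m-1}),\qquad \mathbf c=(c_{k-m+1},\dots,c_k),\qquad \mathbf d^p=(d^p_\ell),\qquad \mathbf d^q=(d^q_\ell).\]
The last two, $\mathbf I^p$ and $\mathbf I^q$, have the entries
\[I^p_\ell=\int_Mu\,P^tf^p_{-\ell}\ {\rm dv}_{g_0},\qquad I^q_\ell=\int_Mu\,P^tf^q_{\ell}\ {\rm dv}_{g_0},\]
where $\ell$ runs over the same ranges as in \eqref{expansion}. These integrals converge absolutely by Lemma \ref{local}.

\begin{lemma}\label{compare}
We have $\mathbf a\approx\mathbf d^p\approx\mathbf I^p$ and $\mathbf c\approx\mathbf I^q\approx\mathbf d^q$.
\end{lemma}

\begin{proof}
On the boundary $x=\pm s+O(s^2)$. By \eqref{trace}, the Taylor series of $\rho\,\pl_ne^p_\ell$ therefore has the form
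\begin{equation}\label{series}
\ell s^{\ell-1}\big(b_0+b_1s+b_2s^2+\cdots\big),
\end{equation}
where $|b_0|>0$ is independent of $\ell$ and $|b_i|\leq C_i\ell^i$. The gradient of the remainder at $p$ in \eqref{expansion} is $O(|z|^{k+m-1/2})$, so it does not contribute to $\mathbf a$. Thus $\mathbf a$ is the image of $\mathbf d^p$ under an admissible matrix.

Next we claim that
\begin{equation}\label{pairing}
I^q_\ell=\sum_{j=0}^kc_j\,[\rho'\pl_nf^q_\ell]_j.
\end{equation}
If $P^th$ vanishes near $q$, we may differentiate \eqref{green} under the integral sign and find $\int uP^th=\sum c_j[\rho'\pl_nh]_j$. Now $f^q_\ell$ is smooth on $M$, and $P^tf^q_\ell$ vanishes at $q$ to order $\ell+N\geq k+5$. Multiply $P^tf^q_\ell$ by cutoff functions which vanish in shrinking neighbourhoods of $q$. The products converge in $C^{k+2}(M)$, so the solutions $h$ of the corresponding Dirichlet problems converge to $f^q_\ell$ in $C^{k+1}(M)$. This proves \eqref{pairing}. As $\rho'\pl_nf^q_\ell$ has a Taylor series of the form \eqref{series}, $\mathbf I^q$ is the image of $\mathbf c$ under an admissible matrix.

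For the remaining two relations, let $\mc W_r(v,h)$ be the boundary term on the semicircle $\{|z|=r\}$ in Green's formula for $P$ and $P^t$. It is the integral of $v\pl_rh-h\pl_rv+\kappa vh$ with respect to arc length, where $\kappa$ is a fixed smooth function of $r$ and of the angle. Green's formula gives
\[I^p_\ell=\pm\lim_{r\to0}\mc W_r(u,f^p_{-\ell}).\]
The remainder in \eqref{expansion} contributes $O(r^{1/2})$ to $\mc W_r$.

For $|\ell-\ell'|<m$, the function $\mc W_r(e^p_{\ell'},f^p_{-\ell})$ has an expansion in integer powers of $r$. This expansion starts at $r^{\ell'-\ell}$, and its first $m$ coefficients are $O(k)$. By Green's formula and Lemma \ref{local}, the derivative of this function in $r$ is $O(r^{\ell'-\ell+N+1})$. It therefore converges as $r\to0$, and its limit is the constant term of the expansion. This term is $0$ if $\ell'>\ell$, is $\pm\pi\ell$ if $\ell'=\ell$, and is $O(k)$ in all cases. Hence $\mathbf I^p$ is the image of $\mathbf d^p$ under an admissible matrix. The same argument at $q$, with $\mc W_r(e^q_{-\ell'},f^q_\ell)$, relates $\mathbf I^q$ to $\mathbf d^q$.
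\end{proof}

\section{Recovering the Surface}\label{recovery}

The vectors $\mathbf a$ and $\mathbf c$ are computed from the data alone. They give a reconstruction formula for $R$.

\begin{proposition}\label{limit}
Let $m\geq A+5$. For any choice of non-zero solutions of \eqref{pade}, the vectors $\mathbf a$ and $\mathbf c$ are non-zero for large $k$, and
\[R(p,q)=\lim_{k\to\infty}\frac1k\log\frac{|\mathbf a|}{|\mathbf c|}.\]
\end{proposition}

\begin{proof}
We extend $u$ and the $e_\ell$ to $S$ as odd functions, and we use Proposition \ref{carleman} twice. Below, $\asymp$ means comparable up to constants independent of $k$.

First take
\[W=-(k-1)\varphi-A\,\mc G(\cdot,q),\qquad v=u-\sum_\ell d^q_\ell\,e^q_{-\ell}.\]
By \eqref{normal}, on the two coordinate discs we have
\[e^W\asymp e^{-k\alpha}|z|^{1-k},\qquad e^W\asymp e^{-k\beta}|w|^{k-1-A}.\]
By \eqref{expansion}, $e^Wv$ is $O(|z|^2)$ at $p$ and $O(|w|^{m-A-5/2})$ at $q$, with the corresponding gradient bounds. Since $m\geq A+5$, Proposition \ref{carleman} applies. The function $Pv$ is supported in the disc around $q$, where $|Pv|\leq Ck^2|\mathbf d^q||w|^{N-k-1}$. Hence
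\begin{equation}\label{first}
\|e^Wv\|\leq Ck^2e^{-k\beta}|\mathbf d^q|.
\end{equation}
On the disc around $p$ we have $v=u$ and $|P^tf^p_{-\ell}|\leq Ck^2|z|^{N-k-m}\leq Ck^2e^{k\alpha}e^W$. Therefore
\begin{equation}\label{upper}
|\mathbf I^p|\leq Ck^2e^{k\alpha}\|e^Wv\|\leq Ck^4e^{k(\alpha-\beta)}|\mathbf d^q|.
\end{equation}
Note that $\mathbf d^q\neq0$, since otherwise \eqref{first} would give $u=0$.

Next take
\[W=-(k+3)\varphi-A\,\mc G(\cdot,p),\qquad v=u-\sum_\ell d^p_\ell\,e^p_{\ell}.\]
On the two discs we now have
\[e^W\asymp e^{-k\alpha}|z|^{-k-3-A},\qquad e^W\asymp e^{-k\beta}|w|^{k+3}.\]
Thus $e^Wv$ is $O(|z|^{m-A-5/2})$ at $p$ and $O(|w|^2)$ at $q$, and the Carleman estimate applies again. Since $Pv$ is supported in the disc around $p$ and $|Pv|\leq Ck^2|\mathbf d^p||z|^{k+1+N}$, we get $\|e^Wv\|\leq Ck^2e^{-k\alpha}|\mathbf d^p|$. On the disc around $q$ we have $v=u$ and $|P^tf^q_\ell|\leq Ck^2|w|^{k-m+2+N}\leq Ck^2e^{k\beta}e^W$. Therefore
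\begin{equation}\label{lower}
|\mathbf I^q|\leq Ck^4e^{k(\beta-\alpha)}|\mathbf d^p|.
\end{equation}
Combining \eqref{upper}, \eqref{lower} and Lemma \ref{compare} yields $\mathbf a\approx e^{k(\alpha-\beta)}\mathbf c$ and $\mathbf c\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surface}]
Let $p\in\Gamma_N$ and $q\in\Gamma_D$ be distinct. The Taylor coefficients $\mc N_{ij}$ at $(p,q)$ are the same for the two operators. We may therefore use the same $m$ and the same solutions of \eqref{pade} for both, and Proposition \ref{limit} gives $R_1(p,q)=R_2(p,q)$. This holds at all nearby pairs too. By Proposition \ref{algebra}, there is a conformal diffeomorphism $\Phi_{p,q}:M_1\to M_2$ which is the identity on boundary arcs around $p$ and $q$.

A conformal diffeomorphism is determined by its restriction to a boundary arc. So $\Phi_{p,q}$ does not change if we change only $p$ or only $q$. Any two pairs $(p,q)$ and $(p',q')$ are linked by such changes, through $(p,q'')$ and $(p',q'')$ with $q''\notin\{p,p'\}$. Hence $\Phi_{p,q}$ is independent of $(p,q)$, and it is the identity on $\Gamma_D\cup\Gamma_N$.
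\end{proof}

\section{Potentials with the Same Data in Genus Zero}

In this section $P=\Delta_g+V$ with $V$ real, and $\star$ is the Hodge star. If $u$ and $v$ are solutions of $P$, the one-form
\[\theta(u,v):=u\star dv-v\star du\]
is closed. Its pull-back to $\pl M$ vanishes wherever both $u$ and $v$ vanish.

\subsection{The double Moutard transformation}
The following lemma is classical, see \cite{Mo,TT}. We include a proof.

\begin{lemma}\label{moutard}
Let $u_1,u_2,u_3$ be solutions of $P$ on an open set. Suppose that $d\Omega_{ij}=\theta(u_i,u_j)$ for $ij=12,23,31$, and that $\Omega_{12}>0$. Then
\[\big(\Delta_g+V+2\Delta_g\log\Omega_{12}\big)\frac{u_1\Omega_{23}+u_2\Omega_{31}+u_3\Omega_{12}}{\Omega_{12}}=0.\]
\end{lemma}

\begin{proof}
By conformal invariance we may work in a flat chart, where $\Delta_g=-\nabla^2$. Let $H$ be the numerator. Expanding the derivatives, we see that the claim is equivalent to
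\begin{equation}\label{bilinear}
\Omega_{12}(\nabla^2H-VH)-2\nabla H\cdot\nabla\Omega_{12}+H\nabla^2\Omega_{12}=0.
\end{equation}
Let $\mathsf J$ be the rotation by a right angle, so that $\nabla\Omega_{ij}=\mathsf J(u_i\nabla u_j-u_j\nabla u_i)$. Put $\{u,v\}=\nabla u\cdot\mathsf J\nabla v$ and $\Sigma=\sum u_3\{u_1,u_2\}$, where sums run over the cyclic permutations of $(1,2,3)$. Since $\sum u_1\nabla\Omega_{23}=0$, we have $\nabla H=\sum\Omega_{23}\nabla u_1$. It follows that
\[\nabla^2H-VH=-2\Sigma,\qquad \nabla H\cdot\nabla\Omega_{12}=H\{u_1,u_2\}-\Omega_{12}\Sigma,\qquad\nabla^2\Omega_{12}=2\{u_1,u_2\}.\]
These three identities give \eqref{bilinear}.
\end{proof}

Let $\omega_1,\omega_2$ be real solutions and let $\Omega$ be a real primitive of $\theta(\omega_1,\omega_2)$. Let $u$ be a third solution and $U_j$ a primitive of $\theta(\omega_j,u)$. Applying the lemma to $(t\omega_1,\omega_2,u)$ with $\Omega_{12}=1+t\Omega$, we find for small $t$ that $(\Delta_g+V_t)u_t=0$, where
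\begin{equation}\label{flow}
V_t:=V+2\Delta_g\log(1+t\Omega),\qquad u_t:=u+t\,\frac{\omega_1U_2-\omega_2U_1}{1+t\Omega}.
\end{equation}
For small $t$, zero is not a Dirichlet eigenvalue of $\Delta_g+V_t$. So $V_t$ has the same data as $V$, provided that $\Omega$ is a smooth function on $M$ and that the following condition holds.
\begin{quote}
$(*)$ For each solution $u$ with $u|_{\pl M}\in C_0^\infty(\Gamma_D)$, the primitives can be chosen so that $\omega_1U_2$ and $\omega_2U_1$ are smooth functions on $M$ which vanish on $\pl M$ and vanish to second order on $\Gamma_N$.
\end{quote}

In both constructions below, $\omega_1$ and $\omega_2$ are linearly independent, and the supports of their boundary values are disjoint. Then $\Omega$ is not constant, since otherwise $\omega_1$ and $\omega_2$ would be proportional on an open set, hence everywhere. Moreover $\pl_n\Omega=\pm(\omega_1\pl_s\omega_2-\omega_2\pl_s\omega_1)=0$, where $s$ is arc length. If $V_t=V_{t'}$, the function $\log\frac{1+t\Omega}{1+t'\Omega}$ is harmonic with zero normal derivative. It is thus constant, which forces $t=t'$. So the potentials $V_t$ are pairwise distinct.

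\subsection{Two arcs on the same boundary component}
Let $\Gamma_D\subset I_D$ and $\Gamma_N\subset I_N$, where $I_D,I_N$ are disjoint closed arcs of a boundary circle $C_0$. The rest of $C_0$ consists of two open arcs $E_1$ and $E_2$, each adjacent to $I_N$. Let $\omega_j$ be any non-zero real solution with
\[\omega_j|_{\pl M}\in C_0^\infty(E_j),\qquad j=1,2.\]

Let $u$ be a solution with $u|_{\pl M}\in C_0^\infty(\Gamma_D)$. The three functions $\omega_1,\omega_2,u$ vanish on the boundary circles other than $C_0$. Since $M$ has genus zero, these circles generate its first homology group. The forms $\theta(\omega_1,\omega_2)$ and $\theta(\omega_j,u)$ are therefore exact.

On the connected arc $I_N\cup E_2$, both $\omega_1$ and $u$ vanish, so we may choose $U_1=0$ there. In the same way we choose $U_2=0$ on $I_N\cup E_1$. The boundary value of $\omega_1$ is supported in $E_1$, where $U_2=0$, so $\omega_1U_2$ vanishes on $\pl M$. Likewise $\omega_2U_1$ vanishes on $\pl M$. On $\Gamma_N$ both factors of each product vanish. This is $(*)$, and Theorem \ref{planar}(i) follows in this case.

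\begin{proof}[Proof of Theorem \ref{planar}\textup{(ii)}]
By \eqref{flow} and the last identity in the proof of Lemma \ref{moutard},
\begin{equation}\label{jacobian}
\pl_tV_t|_{t=0}=2\Delta_g\Omega=\pm4\star(d\omega_1\wedge d\omega_2).
\end{equation}
We first show that these functions span all $k$-jets on $Z$.

Let $T$ be a distribution supported in $Z$ which annihilates every solution with boundary value in $C_0^\infty(E_j)$. The solution $h$ of the Dirichlet problem $Ph=T$ has zero Cauchy data on $E_j$. By unique continuation, $h$ is supported in $Z$. Hence $T=Ph$ annihilates every formal power series solution of $P$ at the points of $Z$. By finite dimensional duality, the jets of $\omega_j$ on $Z$, to any given order, can be those of arbitrary real formal solutions.

In a conformal coordinate $z$ centred at a point of $Z$, every homogeneous harmonic polynomial is the leading term of a formal solution. For $a,b\geq1$, the Jacobian of $(z^a,\bar z^b)$ is a non-zero multiple of $z^{a-1}\bar z^{b-1}$. So the Jacobians of pairs of real homogeneous harmonic polynomials span the real homogeneous polynomials of each degree. We may also require $\omega_1$ to vanish to high order at the other points of $Z$. Descending induction on the degree now shows that the functions \eqref{jacobian} span all $k$-jets on $Z$.

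Choose $L$ pairs of boundary values for $(\omega_1,\omega_2)$ such that the resulting jets form a basis. Apply the $L$ deformations one after the other, with small parameters $t_1,\dots,t_L$. At each step, use the solutions for the current potential with the chosen boundary values, and normalize $\Omega$ to vanish at a fixed point. The final potential has the same data as $V$. Its $k$-jet on $Z$ is a smooth function of $(t_1,\dots,t_L)$ whose differential at $0$ is invertible. The inverse function theorem concludes the proof.
\end{proof}

\subsection{Two different boundary components}
Suppose now that $\Gamma_D\subset C_1$ and $\Gamma_N\subset C_2$, where $C_1\neq C_2$ are boundary circles, and that $P$ is positive. In this case we take $\omega_1$ and $\omega_2$ to be multivalued.

Filling in the other boundary circles with discs turns $M$ into an annulus. Let $\widetilde M$ be the preimage of $M$ in the universal cover of this annulus. It is a strip with discs removed, and its first homology group is generated by the boundaries of those discs. Let $\sigma$ generate the deck group, and choose a smooth real function $\xi$ on $\widetilde M$ with $\xi\circ\sigma=\xi+1$.

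For $\mu\in\rr$, the operator $e^{-\mu\xi}Pe^{\mu\xi}$ descends to $M$ and has real coefficients. Let $\lambda(\mu)$ be its principal Dirichlet eigenvalue. It is real and simple, it depends continuously on $\mu$, and it has an eigenfunction $h_\mu$ which is positive in the interior. We have $\lambda(0)>0$ by assumption, and $\lambda(-\mu)=\lambda(\mu)$ by transposition.

The function $e^{\mu\xi}h_\mu$ is a positive solution of $P-\lambda(\mu)$ on $\widetilde M$. So $\lambda(\mu)$ is at most the first Dirichlet eigenvalue of $P$ on a fixed small disc. If moreover $\lambda(\mu)\geq0$, Harnack's inequality between a fixed interior point and its image under $\sigma$ gives $e^\mu\leq C$. Thus $\lambda(\mu)<0$ for large $\mu$, and there is $\mu>0$ with $\lambda(\pm\mu)=0$. We set
\[\omega_1=e^{\mu\xi}h_\mu,\qquad\omega_2=e^{-\mu\xi}h_{-\mu}.\]
These are independent solutions of $P$ on $\widetilde M$ which vanish on its whole boundary.

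The form $\theta(\omega_1,\omega_2)$ descends to $M$, and its pull-back to $\pl M$ vanishes. It therefore has a primitive $\Omega$ on $M$. Let $u$ be a solution with $u|_{\pl M}\in C_0^\infty(\Gamma_D)$, lifted to $\widetilde M$. The form $\theta(\omega_j,u)$ vanishes along the closed boundary curves of $\widetilde M$, so it is exact. It also vanishes along the line which covers $C_2$. Let $U_j$ be its unique primitive which is zero on this line. By uniqueness,
\[U_1\circ\sigma=e^\mu U_1,\qquad U_2\circ\sigma=e^{-\mu}U_2.\]
Hence $\omega_1U_2$ and $\omega_2U_1$ descend to $M$. They vanish on $\pl M$, and they vanish to second order on $C_2$. This is $(*)$, and the proof of Theorem \ref{planar} is complete. \qed

\subsection{Conductivities}
\begin{proof}[Proof of Corollary \ref{conductivity}]
Put $V=-\gamma^{-1/2}\Delta_g\gamma^{1/2}$. Then $u$ solves the conductivity equation if and only if $v=\gamma^{1/2}u$ solves $(\Delta_g+V)v=0$, and $\Delta_g+V$ is positive. On $\Gamma_N$, where $u=0$, we have $\gamma\pl_nu=\gamma^{1/2}\pl_nv$. The data of $\gamma$ thus depend only on $\gamma|_{\pl M}$ and on the data of $V$.

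Let $V_t$ be given by Theorem \ref{planar}. Define $\gamma_t^{1/2}$ to be the solution of $\Delta_g+V_t$ with boundary value $\gamma^{1/2}|_{\pl M}$; it is positive for small $t$. Then $\gamma_t$ has the same data as $\gamma$. The $\gamma_t$ are pairwise distinct because the $V_t$ are.
\end{proof}

\section{The Ball in Higher Dimensions}

\begin{proof}[Proof of Theorem \ref{ball}]
The ball is conformal to the hemisphere
\[S^n_+=\{(X_0,X_1,X')\in S^n:\ X_1\geq0\},\qquad X'\in\rr^{n-1}.\]
After a M\"obius transformation, we may assume that $\Gamma_D$ and $\Gamma_N$ lie in the boundary caps $\{X_0>\kappa\}$ and $\{X_0<-\kappa\}$ respectively, for some $\kappa\in(0,1)$. By conformal covariance it suffices to treat the operator
\[P=\Delta_{S^n}+c+V,\qquad c=\frac{n(n-2)}4.\]
Indeed, the passage to the ball multiplies potentials, Dirichlet data and Neumann data on $\Gamma_N$ by fixed smooth positive functions.

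Put $\kappa'=\sqrt{1-\kappa^2}$. We use the sphero-conal coordinates
\[X_0=\cos\vartheta\,\sqrt{1-b},\qquad X_1=\sin\vartheta\sin\phi,\qquad X'=\sqrt a\,\cos\phi\ \eta,\]
where $\vartheta\in[0,\pi]$, $\phi\in[0,\pi/2]$, $\eta\in S^{n-2}$, and
\[a=1-\kappa^2\cos^2\vartheta,\qquad b=\kappa'^2\cos^2\phi.\]
We regard $(\cos\phi\ \eta,\sin\phi)$ as a point of the hemisphere $Y=S^{n-1}_+$. These formulas define a smooth map from $[0,\pi]\times Y$ onto $S^n_+$, which is a diffeomorphism away from the rims of the two caps. The faces $\vartheta=0$ and $\vartheta=\pi$ go to the closed caps $\{X_0\geq\kappa\}$ and $\{X_0\leq-\kappa\}$, and the lateral side $\phi=0$ goes to the band between them. The round metric is
\[(a-b)\Big(\frac{d\vartheta^2}{a}+\frac{d\phi^2}{1-b}\Big)+a\cos^2\phi\ d\eta^2.\]

Choose a non-zero function $v\in C_0^\infty(0,\pi)$ with $v\geq0$, and set
\[V=\frac{v(\vartheta)}{a-b}.\]
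Since $a-b\geq\kappa^2\sin^2\vartheta$, this potential is smooth on $S^n_+$. Let $\Delta_\eta$ be the positive Laplacian of $S^{n-2}$, and let $h=(1-b)^{-1}d\phi^2+\cos^2\phi\ d\eta^2$, which is a smooth metric on $Y$. Using the identity
\[\frac{a-b}{a\cos^2\phi}=\frac1{\cos^2\phi}-\frac{\kappa'^2}{a},\]
we find
\begin{equation}\label{separated}
(a-b)P=-a^{\frac{3-n}2}\pl_\vartheta\,a^{\frac{n-1}2}\pl_\vartheta+ca+v-\frac{\kappa'^2}{a}\Delta_\eta+(\Delta_h-cb).
\end{equation}

The Dirichlet realization of $\Delta_h-cb$ on $Y$ commutes with $\Delta_\eta$. Let $(\psi_j)$ be an orthonormal basis of $L^2(Y,h)$ made of joint eigenfunctions, with respective eigenvalues $\mu_j$ and $\lambda_j$. The quadratic form of $\Delta_h$ dominates that of $\Delta_\eta$, so $\mu_j\geq\lambda_j-c\kappa'^2$. Since $a\geq\kappa'^2$,
\[Q_j(\vartheta):=\mu_j+ca-\frac{\kappa'^2\lambda_j}{a}\geq0.\]

Let $Pu=0$ with $u|_{\pl S^n_+}=f\in C_0^\infty(\Gamma_D)$. The pull-back of $u$ to $[0,\pi]\times Y$ is smooth and vanishes on the lateral side. By \eqref{separated}, its coefficients $u_j(\vartheta)=\langle u(\vartheta,\cdot),\psi_j\rangle$ satisfy
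\begin{equation}\label{ode}
-a^{\frac{3-n}2}\big(a^{\frac{n-1}2}u_j'\big)'+(Q_j+v)u_j=0,
\end{equation}
with $u_j(0)=\langle f,\psi_j\rangle$ and $u_j(\pi)=0$. Let $y_0$ and $y_\pi$ be the solutions of \eqref{ode} with
\[y_0(0)=0,\quad y_0'(0)=1,\qquad y_\pi(\pi)=0,\quad y_\pi'(\pi)=-1.\]
Since $a(0)=a(\pi)$, constancy of the weighted Wronskian gives $y_0(\pi)=y_\pi(0)$. Call this number $D_j(v)$. It is positive because $Q_j+v\geq0$, and
\[u_j'(\pi)=-\frac{\langle f,\psi_j\rangle}{D_j(v)}.\]
On $\Gamma_N$, the normal derivative is $\pl_\vartheta$ multiplied by a function independent of $v$. So the data depend on $v$ only through the numbers $D_j(v)$.

The functions $a$ and $Q_j$ are invariant under $\vartheta\mapsto\pi-\vartheta$. Replacing $v$ by $\check v(\vartheta)=v(\pi-\vartheta)$ therefore exchanges the roles of $y_0$ and $y_\pi$, and so $D_j(\check v)=D_j(v)$ for all $j$. Thus the potentials
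\[V_1=\frac{v}{a-b},\qquad V_2=\frac{\check v}{a-b}\]
have the same data. If $v$ is supported in $(0,\pi/2)$, their supports are disjoint.

Finally, transport $V_1$ and $V_2$ to the ball, and let $\gamma_j^{1/2}$ be the solution of $\Delta+V_j$ with boundary value $1$. It is positive by the maximum principle, since $V_j\geq0$. As in the proof of Corollary \ref{conductivity}, $\gamma_1$ and $\gamma_2$ are distinct and have the same data.
\end{proof}

\end{document}
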